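# Quasimodularity and the holomorphic anomaly equation for elliptic fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the quasimodularity and holomorphic anomaly conjectures of Oberdieck and Pixton for every elliptic fibration with a section and integral fibres. The result holds in every dimension, genus and base degree, at the level of Chow groups. The conjectured pole order at $q=0$ holds when the fundamental line bundle is nef and must be corrected otherwise. In particular, the modularity and anomaly equation predicted by higher-genus mirror symmetry hold for all smooth Weierstrass Calabi–Yau threefolds.

## 1. Introduction

Higher-genus mirror symmetry [BCOV] predicts that the Gromov–Witten potentials of a Calabi–Yau manifold are limits of almost holomorphic modular objects, whose failure to be holomorphic obeys a recursion. For the elliptic curve, Li [Li] proved that the B-model is modular and matched it with the formulas of Okounkov and Pandharipande [OkP]. The main target has always been compact threefolds. For elliptically fibred ones the prediction was made explicit in [HST, KMW, AS, HKK]. Oberdieck and Pixton [OP1, Conjectures A and B] formulated it for elliptic fibrations of any dimension.

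### 1.1 Results

Let $\pi:X\to B$ be a flat morphism of smooth connected complex projective varieties whose fibres are integral curves of arithmetic genus one. Assume it has a section, with image $\sigma$. Let $\mathcal L$ be the conormal bundle of the section, and put
$$L=c_1(\mathcal L),\qquad W=\sigma+L/2 .$$
Then $W^2=L^2/4$ and $K_X=\pi^*(K_B+L)$. Define operators
$$\mathsf P=\pi^*\pi_*,\qquad e_{1}=W\mathsf P,\qquad e_{-1}=\mathsf PW,\qquad e_0=1-e_1-e_{-1}.$$
The $e_w$ are orthogonal idempotents.

Call $(g,n,\beta)$ *stable* if $\beta\neq0$ or $2g-2+n>0$. Put $M_{g,n,\beta}=\overline M_{g,n}(B,\beta)$, with cotangent classes $\bar\psi_i$. For $Z\to B$ put $M_{g,n,\beta}[Z]=M_{g,n,\beta}\times_{B^n}Z^n$. Let $\rho:\overline M_{g,n}(X,d)\to M_{g,n,\beta}[X]$ be the natural map, and define
$$\mathcal C_{g,n,\beta}=\sum_{\pi_*d=\beta}q^{W\cdot d}\,\rho_*[\overline M_{g,n}(X,d)]^{\rm vir}.$$
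Chow groups have rational coefficients. Inserting $\gamma_i\in H^*(X)$ gives the homology-valued series $\mathcal C_{g,n,\beta}(\gamma_1,\dots,\gamma_n)$ of [OP1].

Let $C_2=-E_2/24$, $\mathrm{QMod}=\mathbb Q[C_2,E_4,E_6]$ and $\Delta=q\prod_k(1-q^k)^{24}$.

**Theorem 1.** *Let $(g,n,\beta)$ be stable. Let $m\in\frac12L\cdot\beta+\mathbb Z$ satisfy $W\cdot d\ge-m$ for all effective $d$ with $\pi_*d=\beta$.*

**(A)** *We have $\mathcal C_{g,n,\beta}\in A_*(M_{g,n,\beta}[X])\otimes\Delta^{-m}\mathrm{QMod}$. The series $\mathcal C_{g,n,\beta}(e_{w_1}\gamma_1,\dots,e_{w_n}\gamma_n)$ has weight $2g-2+n+\sum w_i$.*

**(B)** *Let $\xi$ denote the gluing maps and $\Delta_B$ the diagonal of $B$. Then*
$$\begin{aligned}\frac{d}{dC_2}\mathcal C_{g,n,\beta}(\gamma_1,\dots,\gamma_n)={}&\xi_*\Delta_B^!\,\mathcal C_{g-1,n+2,\beta}(\gamma_1,\dots,\gamma_n,1,1)\\&+\sum\xi_*\Delta_B^!\big(\mathcal C_{g_1,|S_1|+1,\beta_1}(\gamma_{S_1},1)\boxtimes\mathcal C_{g_2,|S_2|+1,\beta_2}(\gamma_{S_2},1)\big)\\&-2\sum_i\bar\psi_i\,\mathcal C_{g,n,\beta}(\gamma_1,\dots,\mathsf P\gamma_i,\dots,\gamma_n).\end{aligned}$$
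*The middle sum is over ordered stable splittings of the genus, markings and class.*

An irreducible curve $C$ has $W\cdot C=-\frac12L\cdot C$ if $C\subset\sigma$, and $W\cdot C\ge\frac12L\cdot C$ otherwise. So $m$ exists, and if $L$ is nef one may take $m=\frac12L\cdot\beta$, the value conjectured in [OP1]. Section 7 shows that this value can fail when $L$ is not nef.

Suppose now that $X$ is a Calabi–Yau threefold, so $L=-K_B$. Let $N_{g,d}$ be its Gromov–Witten invariants. For $\beta\ne0$ put $F_{g,\beta}=\sum_{\pi_*d=\beta}N_{g,d}\,q^{W\cdot d}$, and define $Z_\beta$ by
$$\exp\Big(\sum_{g\ge0,\ \beta\neq0}F_{g,\beta}u^{2g-2}t^\beta\Big)=\sum_\beta Z_\beta t^\beta .$$

**Corollary 2.**

(a) *For all $g$ and $\beta\ne0$, we have $F_{g,\beta}\in\Delta^{-L\cdot\beta/2}\,\mathrm{QMod}_{2g-2+6L\cdot\beta}$ and*
$$\frac{d}{dC_2}F_{g,\beta}=\beta\cdot(\beta+K_B)\,F_{g-1,\beta}+\sum_{\substack{g_1+g_2=g\\ \beta_1+\beta_2=\beta,\ \beta_i\ne0}}(\beta_1\cdot\beta_2)F_{g_1,\beta_1}F_{g_2,\beta_2}.$$

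(b) *For every $\beta$, the coefficient of $u^k$ in $\Delta^{L\cdot\beta/2}e^{-\beta\cdot(\beta+K_B)C_2u^2}Z_\beta$ is a modular form of weight $k+6L\cdot\beta$. That is, as a Laurent series in $u$, $Z_\beta$ satisfies the modular transformation law of a Jacobi form of weight $0$ and index $\frac12\beta\cdot(\beta+K_B)$.*

(c) *Assume $H^1(\mathcal O_X)=0$ and $H_2(X,\mathbb Z)=H_2(B,\mathbb Z)\oplus\mathbb Z[\text{fibre}]$. Let $\beta$ have arithmetic genus $\ge0$ and be reduced, meaning that all its effective summands are primitive. Then the Huang–Katz–Klemm conjecture [HKK] holds for $\beta$: $Z_\beta$ is a meromorphic Jacobi form.*

This applies, for example, to the elliptic threefold over $\mathbb P^2$, the resolved degree 18 hypersurface in $\mathbb P(1,1,1,6,9)$.

### 1.2 Previous results

The conjectures were known in homology for products $B\times E$ [OP1]. Numerical versions were known for the rational elliptic surface and the Schoen threefold [OP2]. Greer [Gr] proved genus zero modularity results over lines in the base. Oberdieck and Shen [OS] proved the elliptic transformation law of $Z_\beta$ for reduced $\beta$, leaving the modular law open. Pioline and Schimannek [PS] derived the modular properties from the conjectural wave-function property of the partition function.

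In a different direction, anomaly equations are known for the quintic [CGL, GJR], and Li and Wang [LW] have constructed the higher-genus B-model on every compact Calabi–Yau manifold.

To my knowledge, Corollary 2(a) was open even over $\mathbb P^2$. The Chow statement was open even for $B$ a point [OP1, §0.7].

I do not prove the elliptic transformation law for non-reduced classes, treat reducible fibres, or compare with the B-model of [LW].

### 1.3 Method

We realize $X$ as a fixed component of a $\mathbb C^*$-action on a variety $Y$ that is Fano over $B$. For fixed $(g,n,\beta)$, the Gromov–Witten series of $Y$ is then a Laurent polynomial. Localization expresses it as a graph sum over the fixed components. We invert this sum using only the genus zero block belonging to $X$, which we show is quasimodular.

Master spaces with a Calabi–Yau fixed locus appear in [FL, CGL]. The resummation in §4 adapts [Gi2, CGT]. The new points are the relative Fano model, the elimination of the other fixed components in §6, and the modular analysis over an arbitrary base.

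## 2. Conventions and standard facts

### 2.1 Operators

Let $Z,Z'$ be smooth projective varieties with maps to $B$. An *operator* $Z\to Z'$ is a class in $A_*(Z\times_BZ')$, and a *vector* is a class in $A^*(Z)$. Operators compose by refined intersection with the diagonal of the middle factor.

Operators act on each of the $n$ slots of a class on $M_{g,n,\beta}[Z]$. Two slots can be contracted against a class on $Z\times_BZ$, and the result pushed forward by gluing. The usual rules of tensor calculus follow from the functoriality of Gysin maps.

We use multilinear notation, with $\gamma_i$ marking the $i$-th slot. Every formula is an identity between the underlying cycles. It therefore also holds for arbitrary cohomology insertions.

An operator $X\to X$ of dimension $\dim X-k$ has *degree* $k$. The formal variable $z$ has degree one, so $z\mathsf P$ has degree zero. We write $[\ \cdot\ ]_+$ for the part of a series with no negative power of $z$ or $w$.

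### 2.2 Descendants and ancestors

An invertible $e\in A^*(Z)$ defines the pairing $(\gamma,\gamma')=\pi_*(\gamma\gamma'/e)$. We use it to form adjoints, denoted by $*$, and to identify operators with two-slot tensors.

A *theory* on $Z$ is a symmetric collection of classes $[\overline M_{g,n}(Z,d)]^\circ$ that is compatible with forgetful pullback, satisfies the splitting axiom for this pairing, and equals $1/e$ on $\overline M_{0,3}(Z,0)$. Ordinary and twisted virtual classes are examples [CG]. Put
$$\langle\!\langle a_1,\dots,a_n\rangle\!\rangle^t_{g,\beta}=\sum_{k\ge0,\ \pi_*d=\beta}\frac{Q^d}{k!}\,\rho_*\Big(\prod_{i\le n}a_i(\psi_i)\prod_{i>n}t(\psi_i)\cap[\overline M_{g,n+k}(Z,d)]^\circ\Big).$$
A class $d$ with $\pi_*d=0$ is *vertical*. We omit the subscript when $(g,\beta)=(0,0)$. If also $n\le2$, we push forward to $B$ in place of $M_{0,n,0}$.

For a vector $\nu$ with coefficients in the Novikov ideal $\mathfrak m$, define
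$$\Omega^\nu_{g,n,\beta}(\gamma_1,\dots,\gamma_n)=\langle\!\langle\gamma_1,\dots,\gamma_n\rangle\!\rangle^\nu_{g,\beta},\qquad(\gamma',S_\nu(z)\gamma)=(\gamma',\gamma)+\Big\langle\!\Big\langle\gamma',\frac{\gamma}{z-\psi}\Big\rangle\!\Big\rangle^\nu .$$
For stable $(g,n,\beta)$ we have
$$\langle\!\langle a_1,\dots,a_n\rangle\!\rangle^\nu_{g,\beta}=\Omega^\nu_{g,n,\beta}\big([S_\nu a_1]_+(\bar\psi_1),\dots,[S_\nu a_n]_+(\bar\psi_n)\big).\tag{1}$$
Moreover,
$$\Big\langle\!\Big\langle\frac{\cdot}{z-\psi},\frac{\cdot}{w-\psi}\Big\rangle\!\Big\rangle^\nu=\frac{S_\nu^*(z)S_\nu(w)-1}{z+w},\qquad S_\nu^*(-z)S_\nu(z)=1,\qquad S_\nu1=1+\frac\nu z+O(z^{-2}).\tag{2}$$

The standard proofs [KM, Gi2] apply to cycles over $B$. The class $\psi_i-\bar\psi_i$ is the virtual divisor where marking $i$ lies on a vertical rational tail carrying no other of the first $n$ markings. Splitting along it and iterating gives (1). The string equation, together with (1) applied to $\langle\!\langle\frac{\cdot}{z-\psi},\frac{\cdot}{w-\psi},1\rangle\!\rangle^\nu$, gives (2).

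### 2.3 Graph sums

Let $\Theta$ be a symmetric collection of classes on the spaces $M_{g,n,\beta}[Z]$. Define $\mathcal G(\Theta;\mathsf A,\mathsf E)_{g,n,\beta}$ as the sum over connected stable graphs $\Gamma$ of type $(g,n,\beta)$, weighted by $1/|\mathrm{Aut}\,\Gamma|$, of the glued classes with

- $\Theta$ at the vertices,
- $\mathsf A(\bar\psi_i)\gamma_i$ at the legs,
- $\mathsf E(\bar\psi,\bar\psi')$ at the edges.

This sum is finite. An invertible power series of operators $R(z)$ is *symplectic* if $R^*(-z)R(z)=1$. In that case put
$$\Theta\cdot R=\mathcal G\Big(\Theta;\,R,\ \frac{1-R(z)R^*(w)}{z+w}\Big).$$
Then $(\Theta\cdot R_1)\cdot R_2=\Theta\cdot(R_1R_2)$. Indeed, an iterated sum is a sum over graphs with edges of two colours, and the two edge terms add up to the edge term of $R_1R_2$.

### 2.4 Mumford classes

Let $\varpi$ be the universal curve and $f$ the universal map. Let $r(z)$ be an odd power series whose coefficients are linear combinations of powers of divisors on $Z$. Put $\delta(z)=e^{r(z)}$ and
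$$\chi_r=\varpi_*\big(\psi_{n+1}r(\psi_{n+1})\big)-\sum_ir(\psi_i)+\frac12\xi_*\frac{r(\psi)+r(\psi')}{\psi+\psi'}.$$
For $r=\frac{\mathsf B_{2l}}{(2l)!}\frac{c_1(\mathcal M)^k}{k!}z^{2l-1}$, with $\mathsf B_{2l}$ a Bernoulli number and $\mathcal M$ a line bundle, Mumford's formula [CG] identifies $\chi_r$ with the coefficient of $s^k$ in $\mathrm{ch}_{k+2l-1}(R\varpi_*f^*\mathcal M^s)$. Hence $\chi_r$ is compatible with forgetful pullback and is additive under gluing. Multiplication by $e^{\pm\chi_r}$ therefore takes theories to theories.

Exponentiating in the standard way (see [JPPZ]), $e^{-\chi_r}\cap[\ \cdot\ ]^\circ$ is the sum over stable graphs of maps to $Z$ with

- $[\ \cdot\ ]^\circ$ at the vertices and $\delta(\psi)$ at the legs,
- $\frac{1-\delta(\psi)\delta(\psi')}{\psi+\psi'}$ at the edges, called *$\delta$-edges*,
- any number of forgotten markings carrying $\psi(1-\delta(\psi))$, called *$\delta$-tails*.

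Since $\delta$-tails are divisible by $\psi^2$, a vertex that would be stable only because of them contributes zero.

## 3. A Fano fibration containing $X$

Let $s_0,s_1,s_2,s_3$ be the homogeneous coordinates on the bundle of lines $\mathbb P(\mathcal O\oplus\mathcal L^2\oplus\mathcal L^3\oplus\mathcal O)$. Let $\mathbb C^*$ scale $s_3$. The equivariant classes of the coordinate divisors are $H,\ H+2L,\ H+3L,\ H+\lambda$. The Weierstrass model identifies $X$ with $\{s_3=\phi=0\}$, where
$$\phi=s_2^2s_0-s_1^3-\alpha_4s_1s_0^2-\alpha_6s_0^3,\qquad\alpha_k\in H^0(B,\mathcal L^k).$$
On $X$ we have $H=3\sigma$.

Let $Y$ be the blow-up of this $\mathbb P^3$-bundle along $X$. It is smooth. It is the hypersurface $u_0s_3=u_1\phi$ in a $\mathbb P^1$-bundle $\mathbb T$ over the $\mathbb P^3$-bundle. Put
$$U=[u_0=0],\qquad V=[u_1=0]=U-2H-6L+\lambda .$$
On the fibres of $\mathbb T\to B$, the classes $H$ and $U$ are base point free, and $[Y]=H+U+\lambda$ is very ample. By adjunction, $-K_Y=H+U$ modulo classes from $B$. We use Novikov variables
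$$Q^d=Q_1^{d_1}Q_2^{d_2},\qquad d_1=H\cdot d,\quad d_2=U\cdot d,\qquad\Lambda=\mathbb Q[[Q_1,Q_2]].$$

The fixed locus $F\subset Y$ has three components:
$$X=\{s_3=u_0=0\},\qquad P=\{s_3=u_1=0\},\qquad B=\{s_0=s_1=s_2=0\}.$$
Here $P$ is a $\mathbb P^2$-bundle over $B$. Let $\mathcal N$ be the normal bundle of $F$. On $X$ we have $V=0$, and $\mathcal N$ has Chern roots $H+\lambda$ and $2H+6L-\lambda$.

Let $\Omega^Y_{g,n,\beta}=\sum_{\pi_*d=\beta}Q^d\rho_*[\overline M_{g,n}(Y,d)]^{\rm vir}$, taken equivariantly.

**Lemma 3.** *Each $\Omega^Y_{g,n,\beta}$ is a Laurent polynomial in $Q_1,Q_2$.*

*Proof.* For fixed $\beta$, the integers $d_1,d_2$ are bounded below, and the virtual dimension is $d_1+d_2$ plus a constant. The equivariant Chow groups of $M_{g,n,\beta}[Y]$ vanish above its dimension. ∎

From now on set $\lambda=1$. By localization we regard classes and operators on $Y$ as classes and operators on $F$, with the pairing given by $e=e(\mathcal N)$. Let $\epsilon$ be the projector onto the component $X$. Let $S_Y$ be the operator $S_0$ of the equivariant theory of $Y$. Its $Q$-coefficients are rational in $z$.

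## 4. Localization as a graph sum

Fix $r$ on $F$ as in §2.4; it will be chosen in §5.3. Give $F$ the theory
$$[\ \cdot\ ]^\circ=e^{\chi_r}\cap\frac{[\ \cdot\ ]^{\rm vir}}{e(R\varpi_*f^*\mathcal N)}.$$
Double brackets, $\Omega^\nu$ and $S_\nu$ now refer to this theory. Put
$$\mathbb S(z)=\delta(z)S_Y(z)^{-1},$$
with each $Q$-coefficient expanded as a Laurent series at $z=0$.

**Proposition 4.** *There is a vector $\nu\equiv0\bmod\mathfrak m$ such that $R=S_\nu\mathbb S$ is a symplectic power series in $z$, and $\Omega^Y=\Theta\cdot R$. Here*
$$\Theta_{g,n,\beta}(\gamma_1,\dots,\gamma_n)=\sum_{k\ge0}\frac1{k!}\,p_{k*}\,\Omega^\nu_{g,n+k,\beta}\big(\gamma_1,\dots,\gamma_n,T(\bar\psi),\dots,T(\bar\psi)\big),$$
*where $T(z)=z(1-R(z)1)$ and $p_k$ forgets the last $k$ markings.*

*Proof.* **Step 1: localization.** A fixed stable map is a union of maximal connected subcurves mapped to $F$ and of *chains* of rational curves covering orbit closures. Chains are vertical. A node joining a chain to one of these subcurves has nonzero smoothing weight, so it persists throughout its component of the fixed stack. Cut these nodes only.

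By virtual localization [GP] and the splitting axiom, the contribution factors. A subcurve contributes the twisted class $e^{-\chi_r}\cap[\ \cdot\ ]^\circ$. A cut node contributes $1/(-\psi-\psi')$. A chain contributes its localization residue in $\overline M_{0,1}(Y,d)$ or $\overline M_{0,2}(Y,d)$. We never evaluate these residues, so it does not matter that orbits move in families or that nodes inside a chain may be smoothed.

Now expand $e^{-\chi_r}$ by §2.4. We obtain a sum over graphs whose vertices carry $[\ \cdot\ ]^\circ$ and $\delta$-tails, and are joined by chains or $\delta$-edges. A half-edge leading to a chain or a marking has the additional factor $\delta(\psi)$. The same description holds for the vertical genus zero one- and two-point classes of $Y$, where a single chain may also occur.

**Step 2: branches.** A *branch* is a connected vertical genus zero piece of such a graph, attached to a half-edge of a vertex. Its weight, including the factor at that half-edge, is a power series in the cotangent class $z$ there. Define:

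- $t(z)$, the total weight of unmarked branches;
- $J(z)\gamma$, the total weight of branches with one marking, carrying $\gamma$;
- $E(z,w)$, the total weight of unmarked branches attached at two ends.

Stabilizing the map to $B$ contracts exactly such branches. So $\Omega^Y_{g,n,\beta}$ is the sum over stable graphs of type $(g,n,\beta)$ with vertices $\langle\!\langle\cdots\rangle\!\rangle^t$, legs $J(\psi)$ and edges $E(\psi,\psi')$.

To find these weights, take a vertical genus zero class of $Y$ with a distinguished marking carrying $\delta(z)/(-z-\psi)$. If this marking lies on a chain, its contribution is the weight of a branch beginning with that chain. If it lies on a vertex, it carries
$$\frac{\delta(z)\delta(\psi)}{-z-\psi}=\frac{1-\delta(z)\delta(\psi)}{z+\psi}+\frac1{-z-\psi}.$$
The first term gives a branch beginning with a $\delta$-edge. The second has only negative powers of $z$, because $\psi$ is nilpotent there.

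Every branch arises once in this way, except a bare marking, a bare $\delta$-tail and a bare $\delta$-edge. Adding those, and using (2) and the string equation for $Y$, gives
$$\mathbb S\gamma=J\gamma+\Big\langle\!\Big\langle\frac{\cdot}{-z-\psi},J(\psi)\gamma\Big\rangle\!\Big\rangle^t,\qquad t=z-[z\,\mathbb S1]_+,\qquad E=\Big[\frac{1-\mathbb S(z)\mathbb S^*(w)}{z+w}\Big]_+ .\tag{3}$$

**Step 3: ancestors.** Modulo $\mathfrak m$ we have $t=z(1-\delta)=O(z^2)$, and constant maps contribute $e^{\nu/z}$ to $S_\nu$. Hence $\nu\mapsto[S_\nu t]_+|_{z=0}$ is an $\mathfrak m$-adic contraction on vectors $\nu\equiv0\bmod\mathfrak m$. Let $\nu$ be its fixed point. Then $T:=[S_\nu(t-\nu)]_+$ is divisible by $z$.

Write $t=\nu+(t-\nu)$ in the first formula of (3). By (1), a term with $k\ge1$ insertions of $t-\nu$ contains a product of $k$ cotangent classes on $\overline M_{0,k+2}$, so it vanishes. We may thus replace $t$ by $\nu$. By (2),
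$$\mathbb S(z)=J(z)+\operatorname*{Res}_{w=0}\frac{S_\nu(z)^{-1}S_\nu(w)-1}{w-z}J(w)=S_\nu(z)^{-1}[S_\nu J]_+(z).$$
So $R=[S_\nu J]_+$ is a power series. It is symplectic because $S_\nu$, $\delta$ and $S_Y$ all satisfy the symplectic identity. Equations (2) and (3) now give $T=z(1-R1)$.

Finally apply (1) at every vertex, treating the insertions $t-\nu$ as markings. These become $T$, and the legs become $R$. The edges become
$$\Big[\frac{S_\nu(z)S_\nu^*(w)-R(z)R^*(w)}{z+w}\Big]_+=\frac{1-R(z)R^*(w)}{z+w},$$
because $(S_\nu(z)S_\nu^*(w)-1)/(z+w)$ has only negative powers. Since $T$ is divisible by $z$, the remaining classes $\bar\psi$ may be replaced by their pullbacks under $p_k$. The result is $\Theta\cdot R$. ∎

## 5. The genus zero block of $X$

Throughout this section $\hbar=-z$.

### 5.1 A ring of quasimodular functions

Let $q=e^{2\pi i\tau}$ and $D=q\,d/dq$. Put
$$x=\Big(27+\frac{\eta(\tau/3)^{12}}{\eta(\tau)^{12}}\Big)^{-1}=q^{1/3}-15q^{2/3}+\cdots,\qquad a=\sum_{k,l\in\mathbb Z}q^{(k^2+kl+l^2)/3}.$$
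We use the following classical facts [BBG]. The function $x$ is a Hauptmodul for $\Gamma^1(3)$, with values $0$ and $1/27$ at the cusps. The function $a$ is a modular form of weight one for this group. Moreover,
$$a=\sum_d\frac{(3d)!}{d!^3}x^d,\qquad Dx=\tfrac13x(1-27x)a^2,\qquad E_4=(1-24x)a^4,\qquad\Delta=x^3(1-27x)a^{12}.\tag{4}$$

The series $x,a,C_2$ are algebraically independent. Give them weights $0,1,2$, and put
$$\mathcal Q=\mathbb Q[x^{\pm1},(1-27x)^{-1},a^{\pm1},C_2],\qquad\partial=\partial/\partial C_2 .$$
By (4) and Ramanujan's equations,
$$Da=-2C_2a-\tfrac1{12}(1-36x)a^3,\qquad DC_2=-2C_2^2+E_4/288 .$$
So $D$ acts on $\mathcal Q$, raises weight by two, and satisfies $[\partial,D]=-2k$ in weight $k$.

**Lemma 5.** *Let $h\in\mathcal Q$ have weight $k$ and be a Laurent series in integral powers of $q$. Then $h$ is an element of $\mathrm{QMod}[\Delta^{-1}]$ of weight $k$, and $\partial h=dh/dC_2$.*

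*Proof.* Write $h=\sum h_iC_2^i$ with $\partial h_i=0$. Both $h_i(\tau)$ and $h_i(\tau+1)$ are meromorphic modular forms for $\Gamma(3)$. Expansions in powers of $C_2$ with such coefficients are unique, so $h_i(\tau+1)=h_i(\tau)$. Since $\Gamma^1(3)$ contains $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, each $h_i$ is modular for $SL_2(\mathbb Z)$.

By (4), $h_i$ is holomorphic at every point of the upper half-plane where $x$ is finite. The function
$$E_4^3/\Delta=\frac{(1-24x)^3}{x^3(1-27x)}$$
takes every complex value at some $x\in\mathbb C\setminus\{0,1/27\}$. So every $SL_2(\mathbb Z)$-orbit contains such a point, and $h_i\in\mathbb Q[E_4,E_6,\Delta^{-1}]$. ∎

Relate these variables to the Novikov variables by
$$y=-Q_2,\qquad x=Q_1Q_2^2/(1-y)^3 .$$
Both $\Lambda[Q_1^{-1},Q_2^{-1}]$ and $\mathcal K=\mathbb Q((y))\otimes_{\mathbb Q}\mathcal Q$ then embed in $\mathbb Q((y))((x))$. Extend the weight, $D$ and $\partial$ to $\mathcal K$ linearly over $\mathbb Q((y))$. In particular, **$Q_1$ and $Q_2$ have weight zero and are killed by $\partial$.**

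Put $a^{\mathsf w}=\sum_wa^we_w$. Let $G(z)$ be a series of vectors on $X$, or of operators with target $X$, with coefficients in $\mathcal K$. Call it *covariant* if $a^{\mathsf w}G$ has weight zero and $\partial G=2z\mathsf PG$. For a vector $b_0+b_1W$ with $b_i\in\mathcal K[L,\hbar^{\pm1}]$, this holds when
$$\operatorname{wt}b_0=1,\qquad\operatorname{wt}b_1=-1,\qquad\partial b_1=0,\qquad\partial b_0=-2\hbar b_1 .\tag{5}$$

### 5.2 The operator $S_Y$

Call a vector on $F$ *ambient* if it is a polynomial in $H,U,L$. Modulo nilpotents, $(H,U)$ takes the distinct values $(0,-1),(0,0),(-1,-3)$ on $X,P,B$. So the units of the three components are ambient.

By the definition of $e_{\pm1}$ and the projective bundle formula, $1_F-e_0$ is a sum of operators $\gamma\mapsto\alpha\cdot(\alpha',\gamma)$ with $\alpha$ ambient. An operator with source $F$ is therefore determined by its composite with $e_0$ and its values on ambient vectors.

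On $X$, multiplication by $\sigma$ is the operator $\sigma\mathsf P\sigma$. Its composite with $e_0$ on either side is zero. Hence $H$ and $U$ commute with $e_0$.

Write $[\alpha]_k=\prod_{i\le k}(\alpha+i\hbar)/\prod_{i\le0}(\alpha+i\hbar)$, and put
$$I=\sum_{d_1,d_2\ge0}\frac{Q_1^{d_1}Q_2^{d_2}\,[H+U+1]_{d_1+d_2}}{[H]_{d_1}[H+2L]_{d_1}[H+3L]_{d_1}[H+1]_{d_1}[U]_{d_2}[V]_{d_2-2d_1}} .$$
Let $\hat H=H+\hbar Q_1\partial_{Q_1}$ and $\hat U=U+\hbar Q_2\partial_{Q_2}$.

**Lemma 6.**

(a) *For ambient $\gamma$, we have $S_Y^{-1}\gamma=\mathcal D_\gamma(e^{y/\hbar}I)$, where $\mathcal D_\gamma$ is a polynomial in $Q_1,Q_2,L,\hbar,\hat H,\hat U$. One may take $\mathcal D_1=1$ and $\mathcal D_H=\hat H$.*

(b) *$S_Y^{-1}e_0=e^{c/\hbar}e_0$ for a rational linear combination $c$ of $Q_1$ and $Q_2$.*

*Proof.* For vertical $d\neq0$, let $\mathsf K_d$ be the operator $(\mathrm{ev}_1\times\mathrm{ev}_2)_*[\overline M_{0,2}(Y,d)]^{\rm vir}$. The quantum differential equations are
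$$\hat H\,S_Y^{-1}=S_Y^{-1}\Big(H+\sum_dd_1Q^d\mathsf K_d\Big),\qquad\hat U\,S_Y^{-1}=S_Y^{-1}\Big(U+\sum_dd_2Q^d\mathsf K_d\Big).\tag{6}$$
By [KKP], the vertical genus zero virtual classes of $Y$ are obtained from those of $\mathbb T$ by applying the localized Euler class of $\mathcal E=\varpi_*f^*\mathcal O(Y)$.

(a) The bundle $\mathbb T$ is associated with $\mathcal L$ and a $\mathbb C^*$-action on a smooth projective toric fourfold. Thus $S_Y^{-1}\gamma$ and $\mathsf K_d\gamma$ come from the equivariant Euler-twisted theory of that fourfold, with equivariant parameters $L$ and $\lambda$.

Givental's equivariant mirror theorem [Gi1] identifies $S_Y^{-1}1$ with $I$, up to the change of variables given by the first two terms at $\hbar=\infty$. Here $I=1+Q_2/\hbar+O(\hbar^{-2})$. So $S_Y^{-1}1=e^{y/\hbar}I$.

If $\gamma$ has degree $k$ in $H,U,L,\lambda$, then $\mathsf K_d\gamma$ is a polynomial in these classes of degree $k+1-d_1-d_2\le k$. Induction on $k$, using (6), proves (a).

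(b) Where $\mathrm{ev}_1\ne\mathrm{ev}_2$, the map $\mathcal E\to\mathrm{ev}_1^*\mathcal O(Y)\oplus\mathrm{ev}_2^*\mathcal O(Y)$ is surjective, by fibrewise very ampleness. Let $\mathcal E'$ be its kernel. Off the diagonal, $\mathsf K_d$ is the Gysin restriction of
$$(\mathrm{ev}_1\times\mathrm{ev}_2)_*\big(e(\mathcal E')\cap[\overline M_{0,2}(\mathbb T,d)]^{\rm vir}\big).$$
Extend this equivariant class to $\mathbb T\times_B\mathbb T$. By the projective bundle formula, the extension is an $A^*(B)$-combination of products of ambient classes. So its restriction to $Y\times_BY$ kills $e_0$.

The difference between $\mathsf K_d$ and this restriction is supported on the diagonal $Y$, and has dimension $\dim Y-1+d_1+d_2$. It is therefore a multiple of the identity, and vanishes unless $d_1+d_2=1$. Thus $\sum Q^d\mathsf K_de_0=ce_0$ with $c$ linear.

Write $e^{-c/\hbar}S_Y^{-1}e_0=\sum Q^d\varphi_d$. By (6), $\hbar d_1\varphi_d+[H,\varphi_d]=0$ and $\hbar d_2\varphi_d+[U,\varphi_d]=0$. Expanding in $\hbar^{-1}$ shows that $\varphi_d=0$ for $d\neq0$. ∎

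### 5.3 Restriction to $X$

Put $\theta=x\partial_x$, so that $\hat H=H+\hbar\theta$. On $X$ define
$$I^X=\sum_{d\ge0}x^dI_d,\qquad I_d=\frac{[3H+6L]_{3d}}{[H]_d[H+2L]_d[H+3L]_d},\qquad\mu=W\log\frac q{x^3}-\frac L2\log(1-27x).$$

**Lemma 7.** *There is an operator $N_0=1+O(\hbar^{-1})$ of degree zero on the span of $1$ and $W$, with $N_01=1+O(\hbar^{-2})$, such that*
$$\hat H^kI^X=e^{\mu/\hbar}N_0(\mathcal H^ka)\qquad(k\ge0).$$
*Here the $\mathcal H^ka$ are covariant vectors of degree $k$ with coefficients in $\mathcal Q\cap\mathbb Q[[x]]$. The coefficient of $W$ in $\mathcal Ha$ is $3/((1-27x)a)$.*

*Proof.* The recursion for $I_d$ and the relation $H(H+3L)=0$ give
$$\hat H(\hat H+3L)I^X=27x\big(\hat H+2L+\tfrac\hbar3\big)\big(\hat H+2L+\tfrac{2\hbar}3\big)I^X .$$
Set
$$v=\frac{27x}{1-27x},\qquad\kappa=\frac{v-3}2,\qquad\omega=(1-27x)a^2,\qquad p=\frac3\omega(W+\hbar D).$$
By (4), $e^{-\mu/\hbar}\hat He^{\mu/\hbar}=p+\kappa L$, and $[p,h]=\hbar\,\theta h$ for functions $h(x)$.

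Write $I^X=e^{\mu/\hbar}a\varphi$ and substitute. The terms linear in $L$ cancel, since $\theta\kappa=v\kappa+2v$. What remains is
$$\big(p^2-\hbar vp-\tfrac29\hbar^2v\big)(a\varphi)=(\kappa^2+4v)L^2a\varphi=\frac{9(1-24x)}{4(1-27x)^2}L^2a\varphi .$$
Since $\theta^2a=v\theta a+\frac29va$, the left side equals $a\,\omega^{-1}p(\omega p\varphi)$. By (4),
$$(W+\hbar D)^2\varphi=\tfrac14L^2E_4\,\varphi .$$

Write $\varphi=\sum\varphi_kq^k$, so $\varphi_0=1$. The equation says that $k\hbar(k\hbar+2W)\varphi_k$ is the $q^k$-coefficient of $\frac14L^2(E_4-1)\varphi$. Hence $\varphi=1+O(\hbar^{-2})$.

Define $N_01=\varphi$ and $N_0W=(W+\hbar D)\varphi$. Then $(W+\hbar D)\circ N_0=N_0\circ\nabla$, where
$$\nabla(b_0+b_1W)=\big(\hbar Db_0+\tfrac14L^2E_4b_1\big)+(b_0+\hbar Db_1)W .$$
The asserted formula holds with $\mathcal H=3\omega^{-1}\nabla+\kappa L$.

The vector $a\cdot1$ satisfies (5). If $b_0+b_1W$ satisfies (5), the commutator $[\partial,D]$ gives
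$$\partial(b_0+\hbar Db_1)=0,\qquad\partial\big(\hbar Db_0+\tfrac14L^2E_4b_1\big)=-2\hbar(b_0+\hbar Db_1).$$
As $\omega$ has weight two, $\mathcal H$ preserves (5). ∎

Next we separate the factors of $I|_X$ coming from the normal bundle. For $h_\pm(s)=\log(1\pm s)$, put
$$\ell_\pm(s)=\frac1\hbar\int_0^sh_\pm+\frac12h_\pm(s)+\sum_{l\ge1}\frac{\mathsf B_{2l}}{(2l)!}\hbar^{2l-1}h_\pm^{(2l-1)}(s).$$
Every term has positive total degree in $(s,\hbar)$. By the Euler–Maclaurin formula,
$$\ell_\pm(s+k\hbar)-\ell_\pm(s)=\sum_{i=1}^kh_\pm(s+i\hbar).$$
Write
$$\ell=\ell_+(H)+\ell_-(2H+6L)=\ell_{-1}/\hbar+\ell_0+r(\hbar).$$
**This defines the odd series $r$ on $X$.** We take $r=0$ on the other components. The class $\ell_{-1}$ has codimension at least two, and $e(\mathcal N)|_X=-e^{2\ell_0}$.

Define
$$\nu_0=y+\mu-(3H+6L)\log(1-y)+\ell_{-1},\qquad N=e^{c/\hbar}e_0+e^{\nu_0/\hbar}N_0(1-e_0).$$
Then $N=1+O(z^{-1})$. Let $j:X\to F$ be the operator with $je_0=e_0$ that sends $1$ and $H$ to the ambient vectors $1$ and $H$.

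**Lemma 8.** *We have $\epsilon\mathbb S=e^{\ell_0}NG$, where $G$ is covariant with coefficients in $\mathcal K\cap\Lambda$. Moreover $Gj=(1+G_1+G_2+\cdots)G_0$, where $G_k$ has degree $k$. The operators $G_0^{\pm1}$ are polynomials in $z$ with coefficients in $\mathcal K\cap\Lambda$, and $G_01=a/(1-y)$.*

*Proof.* Since $V|_X=0$, only terms with $(d_1,d_2)=(d,2d+k)$ and $k\ge0$ survive in $I|_X$. With $H_d=H+d\hbar$,
$$I|_X=e^\ell\sum_{d,k\ge0}(Q_1Q_2^2)^dy^kI_d\,\frac{[3H_d+6L]_k}{k!\,\hbar^k}\,e^{-\ell_+(H_d)-\ell_-(2H_d+6L+k\hbar)} .$$
In each degree the last factor is a polynomial in $k$. Replace $k$ there by $y\partial_y$, and use
$$\sum_ky^k\frac{[\alpha]_k}{k!\,\hbar^k}=(1-y)^{-1-\alpha/\hbar}.$$
This gives
$$I|_X=e^\ell(1-y)^{-(3H+6L)/\hbar}\,\frac{1+\mathcal P_1+\mathcal P_2+\cdots}{1-y}\,I^X,\tag{7}$$
where $\mathcal P_k\in\mathbb Q[[y]][\hat H,L,\hbar^{\pm1}]$ is homogeneous of degree $k$. The sum converges $\hbar$-adically, since $\mathcal P_kI^X$ is divisible by $\hbar^{k-\dim X}$.

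Moving $\hat U$ past $e^{y/\hbar}(1-y)^{-(3H+6L)/\hbar}$ turns it, in the coordinates $(x,y)$, into
$$\hbar y\partial_y+\Big(2+\frac{3y}{1-y}\Big)\hat H+\frac{6L}{1-y}+y-1 .$$
Also $\delta(z)$ cancels the factor $e^{r(\hbar)}$ in $e^\ell$. By Lemmas 6(a) and 7, for ambient $\gamma$ each homogeneous part of $G\gamma$ is a combination of the vectors $\mathcal H^ka$ with coefficients in $\mathbb Q[[y]][Q_1,L,\hbar^{\pm1}]$. So $G\gamma$ is covariant.

By Lemma 6(b), $Ge_0=e^{-\ell_0}\delta(z)e_0$. This has rational coefficients and is killed by $\mathsf P$, so it is covariant too. Hence $G$ is covariant.

By (7), $Gj$ has no terms of negative degree. Its degree zero part $G_0$ is the identity on $e_0$ and sends
$$1\mapsto a/(1-y),\qquad H\mapsto\mathcal Ha/(1-y).$$
This is triangular, and its diagonal entries are units of $\mathcal K\cap\Lambda$. ∎

Give $X$ the pairing $-\pi_*(\gamma\gamma')$. Multiplication by $e^{\ell_0}$ identifies it isometrically with the component $X$ of $F$.

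**Proposition 9.** *Write $\epsilon R=e^{\ell_0}\mathsf R$. Then:*

1. *$\mathsf R$ has coefficients in $\mathcal K$, and $a^{\mathsf w}\mathsf R$ has weight zero.*
2. *$\partial\mathsf R=\mathsf M\mathsf R$, where $\mathsf M(z)=2z\mathsf P+\mathsf M_0$. The operator $\mathsf M_0$ is independent of $z$ and has only terms of positive degree.*
3. *$\mathsf R1=a/(1-y)$ modulo positive degree, and $\nu|_X=\nu_0$ modulo codimension at least two.*

*Proof.* Solving degree by degree, factor
$$1+G_1+G_2+\cdots=G_-G_+ .$$
Here $G_\pm-1$ have only terms of positive degree, $G_+$ is a power series in $z$, and $G_--1$ has only negative powers of $z$. The recursion uses only ring operations and truncation in $z$. So the coefficients of $G_\pm$ lie in $\mathcal K\cap\Lambda$, and $a^{\mathsf w}G_\pm a^{-\mathsf w}$ has weight zero.

The operator $S_\nu$ preserves the components of $F$, so
$$\epsilon R=\big(S_\nu e^{\ell_0}NG_-e^{-\ell_0}\big)\,e^{\ell_0}G_-^{-1}G .$$
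Compose with $j$. Both $\epsilon Rj$ and $G_-^{-1}Gj=G_+G_0$ are power series in $z$, and the latter is invertible. So the bracket is a power series. It is also $1+O(z^{-1})$, so it equals $1$. Thus
$$\mathsf R=G_-^{-1}G,\qquad S_\nu^{-1}|_X=e^{\ell_0}NG_-e^{-\ell_0}.$$
This proves part 1 and the first claim of part 3.

By (2), $\nu$ is the $\hbar^{-1}$-coefficient of $S_\nu^{-1}1$. That coefficient of $G_-$ has degree at least two. That of $N_0$ has degree one and kills $1$. The second claim of part 3 follows.

Finally, covariance gives $\partial\mathsf R=\mathsf M\mathsf R$ with $\mathsf M=G_-^{-1}(2z\mathsf PG_--\partial G_-)$. The difference $\mathsf M-2z\mathsf P$ has positive degree and no positive powers of $z$. Since $\mathsf M=\partial(\mathsf Rj)(\mathsf Rj)^{-1}$, it has no negative powers either. ∎

## 6. Proof of Theorem 1

### 6.1 Eliminating the other fixed components

Inverting Proposition 4 directly would produce edges involving the blocks of $P$ and $B$, which we have not computed. We replace those blocks by a complement built from $\mathsf R$ alone.

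Put
$$\mathsf A(z)=\mathsf R^*(-z),\qquad\Pi(z)=\mathsf A(z)\mathsf R(z)=R(z)^{-1}\epsilon R(z),\qquad\Pi_0=\Pi(0).$$
Since $e_w^*=e_{-w}$, the operator $\mathsf Ae_w$ has weight $w$. Differentiating $\mathsf R\mathsf A=1$ gives $\mathsf M^*(-z)=-\mathsf M(z)$. Hence
$$\partial\mathsf A=-\mathsf A\mathsf M .\tag{8}$$
So the projector $\Pi$ has weight zero and $\partial\Pi=0$. It also satisfies $\Pi^*(-z)=\Pi(z)$.

Following Kato [Ka, I.4.6], set
$$\mathsf U=\big(\Pi\Pi_0+(1-\Pi)(1-\Pi_0)\big)\big(1-(\Pi-\Pi_0)^2\big)^{-1/2}.$$
This is a power series in $z$, because $\Pi-\Pi_0=O(z)$. The operator $(\Pi-\Pi_0)^2$ commutes with both projectors. It follows that $\mathsf U\Pi_0=\Pi\mathsf U$ and $\mathsf U^*(-z)\mathsf U(z)=1$. The coefficients of $\mathsf U$ lie in $\mathcal K$, have weight zero, and are killed by $\partial$.

Define
$$\mathsf E(z,w)=\frac{1-\mathsf A(z)\mathsf A^*(w)-\mathsf U(z)(1-\Pi_0)\mathsf U^*(w)}{z+w}.$$
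The numerator vanishes at $w=-z$, so $\mathsf E$ is a power series of weight zero. By (8),
$$\partial\mathsf E=\mathsf A(z)\frac{\mathsf M(z)-\mathsf M(-w)}{z+w}\mathsf A^*(w)=2\,\mathsf A(z)\,\mathsf P\,\mathsf A^*(w).\tag{9}$$

For $n\ge1$ and insertions on $X$, put
$$\Xi_{g,n,\beta}(\gamma_1,\dots,\gamma_n)=\Theta_{g,n,\beta}(e^{\ell_0}\gamma_1,\dots,e^{\ell_0}\gamma_n).$$

**Proposition 10.** *For $n\ge1$, we have $\Xi_{g,n,\beta}=\mathcal G(\Omega^Y;\mathsf A,\mathsf E)_{g,n,\beta}$.*

*Proof.* Let
$$R'(z)=R(z)^{-1}\epsilon+\mathsf U(z)R(0)^{-1}(1-\epsilon).$$
Its two summands are isometries onto the image and the kernel of $\Pi$, so $R'$ is symplectic. Its edge term is $\mathsf E$, and $R'\epsilon\,e^{\ell_0}=\mathsf A$. The right side of the proposition is therefore $\Omega^Y\cdot R'=\Theta\cdot(RR')$, evaluated on the $e^{\ell_0}\gamma_i$.

The operator $RR'$ commutes with $\epsilon$ and is the identity on $X$. So its edge term has no component involving $X$. Since domain curves are connected, $\Theta$ vanishes unless all its insertions lie on one component of $F$. A vertex carrying a leg can therefore carry no edge. As $n\ge1$ and graphs are connected, only the graph without edges contributes. ∎

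### 6.2 The leading term

The virtual dimension of $\overline M_{g,n}(X,d)$ depends only on $(g,n,\beta)$, because $K_X$ is pulled back from $B$.

**Lemma 11.** *Modulo classes of lower dimension, $\Xi_{g,n,\beta}=c_{g,n,\beta}\,\Delta^{-L\cdot\beta/2}\,\mathcal C_{g,n,\beta}$, where*
$$c_{g,n,\beta}=(-1)^{g-1}\Big(\frac{1-y}a\Big)^{2g-2+n}\Big(\frac{ay}{1-y}\Big)^{6L\cdot\beta}.$$

*Proof.* The normal weights are $1$ and $-1$, and $(2H+6L)\cdot d$ is even. By Riemann–Roch, the leading term of $[\ \cdot\ ]^\circ$ is $(-1)^{g-1}[\ \cdot\ ]^{\rm vir}$.

Now use Proposition 9(3). Insertions of the scalar part of $\nu$ push forward to zero. Insertions of its parts of codimension at least two lower the dimension. By the divisor equation and (4), its divisor part replaces $Q^d$ by
$$Q^de^{\mu\cdot d}(1-y)^{-(3H+6L)\cdot d}=q^{W\cdot d}\,\Delta^{-L\cdot\beta/2}\Big(\frac{ay}{1-y}\Big)^{6L\cdot\beta}.$$
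Here we used $Q^d=(x(1-y)^3)^{H\cdot d}y^{6L\cdot\beta}$ and $H=3W-\frac32L$.

Finally, $T|_X=z\big(1-\frac a{1-y}\big)$ plus terms of degree at least two, and those terms lower the dimension. By the dilaton equation, the first term contributes the factor $\big(\frac{1-y}a\big)^{2g-2+n}$. ∎

### 6.3 Conclusion

**Quasimodularity for $n\ge1$.** The graph sum in Proposition 10 is finite. By Lemma 3, its vertices have coefficients in $\mathcal K$ of weight zero. Its edges have weight zero, and a leg $\mathsf Ae_w$ has weight $w$. So $\Xi(e_{w_1}\gamma_1,\dots,e_{w_n}\gamma_n)$ lies in $A_*\otimes\mathcal K$ and has weight $\sum w_i$.

By Lemma 11, the corresponding component of $\Delta^{-L\cdot\beta/2}\mathcal C_{g,n,\beta}$ lies in $A_*\otimes\mathcal K$ and has weight
$$2g-2+n+\sum w_i-6L\cdot\beta .$$
It is independent of $y$. Taking the coefficient of $y^0$ shows that it lies in $A_*\otimes\mathcal Q$. It involves only integral powers of $q$, since $W\cdot d-\frac12L\cdot\beta=\sigma\cdot d$. By Lemma 5, it lies in $A_*\otimes\mathrm{QMod}[\Delta^{-1}]$.

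**The anomaly equation for $n\ge1$.** Apply $\partial$ to Proposition 10. It kills the vertices. By (8), the legs contribute
$$-\sum_i\Xi\big(\dots,(2\bar\psi_i\mathsf P+\mathsf M_0)\gamma_i,\dots\big).$$
By (9), differentiating an edge cuts it into two legs joined by the operator $2\mathsf P$. Each resulting piece has a leg, so it resums to $\Xi$. For the pairing $-\pi_*$, the operator $\mathsf P$ is the tensor $-1\otimes1$. After dividing by the two orientations of the edge, the edges contribute
$$-\xi_*\Delta_B^!\,\Xi(\dots,1,1)-\sum\xi_*\Delta_B^!\big(\Xi(\dots,1)\boxtimes\Xi(\dots,1)\big).$$

Take the part of top dimension. The terms with $\mathsf M_0$ drop out. We have $\partial c_{g,n,\beta}=0$ and
$$c_{g-1,n+2,\beta}=c_{g_1,|S_1|+1,\beta_1}\,c_{g_2,|S_2|+1,\beta_2}=-c_{g,n,\beta}.$$
Lemma 11 now gives (B).

**The case $n=0$.** Let $p$ forget the only marking. If $\beta\ne0$, choose an ample divisor $A$ on $B$. Then
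$$p_*\mathcal C_{g,1,\beta}(\pi^*A)=(A\cdot\beta)\,\mathcal C_{g,0,\beta}.$$
If $\beta=0$ and $g\ge2$, use instead $p_*(\bar\psi_1\mathcal C_{g,1,0}(1))=(2g-2)\,\mathcal C_{g,0,0}$. These identities give quasimodularity and the weight.

Apply the same operations to (B). Its last term vanishes, since $\mathsf P\pi^*=0$. The other terms all acquire the same factor, since $A\cdot\beta_1+A\cdot\beta_2=A\cdot\beta$ and $(2g_1-1)+(2g_2-1)=2g-2$. This proves (B) for $n=0$.

**The pole order.** By (B), every iterated $C_2$-derivative of $\mathcal C_{g,n,\beta}$ is linear in products of series $\mathcal C$ whose base classes sum to $\beta$. Each is therefore $O(q^{-m})$.

Expand $\Delta^m\mathcal C_{g,n,\beta}$ in powers of $C_2$. Its modular coefficients are $\mathbb Q[C_2]$-combinations of its $C_2$-derivatives. They are thus regular at $q=0$, so they lie in $A_*\otimes\mathbb Q[E_4,E_6]$. This completes the proof of Theorem 1. ∎

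## 7. Calabi–Yau threefolds and the pole order

*Proof of Corollary 2.* First, $L$ is nef. Suppose $L\cdot C<0$ for an irreducible curve $C\subset B$. Then $\alpha_4$ and $\alpha_6$ vanish on $C$, and smoothness of $X$ forces $d\alpha_6\ne0$ along $C$. So $C^2=6L\cdot C$. Adjunction gives $2p_a(C)-2=5L\cdot C\le-5$, which is impossible.

(a) Take degrees in Theorem 1 with $n=0$, as in [OP1, §0.5]. By the divisor equation, the first term of (B) gives $\beta^2F_{g-1,\beta}$. The splittings with $\beta_1,\beta_2\neq0$ give the quadratic term.

If some $\beta_i=0$, only constant maps of genus one contribute on that side. Since $\pi_*c_2(X)=12L$, each of the two orderings contributes
$$-\frac1{24}\Big(\int_Xc_2(X)\,\pi^*\beta\Big)F_{g-1,\beta}=\frac12(K_B\cdot\beta)F_{g-1,\beta}.$$

(b) Exponentiating (a) gives $\frac d{dC_2}Z_\beta=\beta\cdot(\beta+K_B)\,u^2Z_\beta$. So the stated coefficients are quasimodular of the stated weight and independent of $C_2$.

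(c) Let $h$ be the arithmetic genus of $\beta$, and let $l$ be the greatest length of a decomposition of $\beta$ into nonzero effective classes. By [OS, Theorem 3] and the GW/PT correspondence [Pa],
$$Z_\beta=\sum_{i=1-l}^hf_i(q)\,\phi_{-2,1}^{\,i-1}\phi_{0,1}^{\,h-i}$$
for some series $f_i$. Here $\phi_{-2,1}$ and $\phi_{0,1}$ are the standard weak Jacobi forms of index one.

After multiplication by $e^{-(2h-2)C_2u^2}$, the $i$-th product of Jacobi forms has modular Taylor coefficients. It begins with a nonzero constant times $u^{2i-2}$. By (b) and induction on $i$, the series $\Delta^{L\cdot\beta/2}f_i$ is a modular form of weight $2i-2+6L\cdot\beta$. Hence $\Delta^{L\cdot\beta/2}\phi_{-2,1}^{\,l}Z_\beta$ is a weak Jacobi form. ∎

**Example: $m=\frac12L\cdot\beta$ can fail if $L$ is not nef.** Let $B=\mathbb P(\mathcal O\oplus\mathcal O(6))$ over $\mathbb P^3$, and let $h$ be the hyperplane class of $\mathbb P^3$. Let $D_0$ be the section with normal bundle $\mathcal O(-6)$, and put $L=D_0+5h$. Take $\alpha_4=0$. Let $\alpha_6$ cut out the disjoint union of $D_0$ and a general member of $|5(D_0+6h)|$. Then $X$ is smooth.

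Let $\beta$ be the class of a line in $D_0$. Then $L\cdot\beta=-1$, so the value $m=\frac12L\cdot\beta$ would force $\mathcal C_{0,0,\beta}=O(q^{1/2})$.

The cusps of the fibres over $D_0$ form a $\mathbb P^3$ disjoint from $\sigma$, with normal bundle $\mathcal O(-2)\oplus\mathcal O(-3)$. Its lines are exactly the curves over $\beta$ with $W\cdot d=-\frac12$. Their contribution on $M_{0,0,\beta}=\mathrm{Gr}(2,4)$ is
$$c_1(\mathcal S)\,c_2(\mathcal S\otimes\det\mathcal S)=-5\,[\text{line}],$$
where $\mathcal S$ is the tautological bundle. So the coefficient of $q^{-1/2}$ is nonzero.

## References

- [AS] M. Alim, E. Scheidegger, *Topological strings on elliptic fibrations*, arXiv:1205.1784.
- [BBG] B. Berndt, S. Bhargava, F. Garvan, *Ramanujan's theories of elliptic functions to alternative bases*, Trans. AMS 347 (1995).
- [BCOV] M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, *Kodaira–Spencer theory of gravity and exact results for quantum string amplitudes*, Comm. Math. Phys. 165 (1994).
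- [CG] T. Coates, A. Givental, *Quantum Riemann–Roch, Lefschetz and Serre*, Ann. of Math. 165 (2007).
- [CGL] H.-L. Chang, S. Guo, J. Li, *Polynomial structure of Gromov–Witten potential of quintic 3-folds*, Ann. of Math. 194 (2021); *BCOV's Feynman rule of quintic 3-folds*, arXiv:1810.00394.
- [CGT] T. Coates, A. Givental, H.-H. Tseng, *Virasoro constraints for toric bundles*, Forum Math. Pi 12 (2024).
- [FL] H. Fan, Y.-P. Lee, *Towards a quantum Lefschetz hyperplane theorem in all genera*, Geom. Topol. 23 (2019).
- [Gi1] A. Givental, *A mirror theorem for toric complete intersections*, Progr. Math. 160 (1998).
- [Gi2] A. Givental, *Gromov–Witten invariants and quantization of quadratic Hamiltonians*, Mosc. Math. J. 1 (2001).
- [GJR] S. Guo, F. Janda, Y. Ruan, *Structure of higher genus Gromov–Witten invariants of quintic 3-folds*, arXiv:1812.11908.
- [GP] T. Graber, R. Pandharipande, *Localization of virtual classes*, Invent. Math. 135 (1999).
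- [Gr] F. Greer, *Modular forms from Noether–Lefschetz theory*, Algebra Number Theory 14 (2020).
- [HKK] M.-x. Huang, S. Katz, A. Klemm, *Topological string on elliptic CY 3-folds and the ring of Jacobi forms*, arXiv:1501.04891.
- [HST] S. Hosono, M.-H. Saito, A. Takahashi, *Holomorphic anomaly equation and BPS state counting of rational elliptic surface*, Adv. Theor. Math. Phys. 3 (1999).
- [JPPZ] F. Janda, R. Pandharipande, A. Pixton, D. Zvonkine, *Double ramification cycles with target varieties*, J. Topol. 13 (2020).
- [Ka] T. Kato, *Perturbation Theory for Linear Operators*, Springer.
- [KKP] B. Kim, A. Kresch, T. Pantev, *Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee*, J. Pure Appl. Algebra 179 (2003).
- [KM] M. Kontsevich, Yu. Manin, *Relations between the correlators of the topological sigma-model coupled to gravity*, Comm. Math. Phys. 196 (1998).
- [KMW] A. Klemm, J. Manschot, T. Wotschke, *Quantum geometry of elliptic Calabi–Yau manifolds*, arXiv:1205.1795.
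- [Li] S. Li, *BCOV theory on the elliptic curve and higher genus mirror symmetry*, arXiv:1112.4063.
- [LW] S. Li, M. Wang, *On the exact quantization of BCOV theory on Calabi–Yau manifolds*, arXiv:2610.21927.
- [OkP] A. Okounkov, R. Pandharipande, *Gromov–Witten theory, Hurwitz theory, and completed cycles*, Ann. of Math. 163 (2006).
- [OP1] G. Oberdieck, A. Pixton, *Holomorphic anomaly equations and the Igusa cusp form conjecture*, Invent. Math. 213 (2018).
- [OP2] G. Oberdieck, A. Pixton, *Gromov–Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations*, Geom. Topol. 23 (2019).
- [OS] G. Oberdieck, J. Shen, *Curve counting on elliptic Calabi–Yau threefolds via derived categories*, arXiv:1608.07073.
- [Pa] J. Pardon, *Universally counting curves in Calabi–Yau threefolds*, arXiv:2308.02948.
- [PS] B. Pioline, T. Schimannek, *Revisiting the quantum geometry of torus-fibered Calabi–Yau threefolds*, SciPost preprint 202601_00060.
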